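\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsfonts}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}

\begin{document}

\title[Tangent flows at Clifford cylinders]
{Uniqueness of Tangent Flows and Rigidity for Clifford Cylinders}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $\Sigma=S^p(\sqrt p)\times S^q(\sqrt q)\times\R^m$, with
$p,q,m\geq1$, be regarded as a self-shrinker of arbitrary codimension.
We prove that if one tangent flow of a mean curvature flow is $\Sigma$
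with multiplicity one, then it is the only tangent flow at that point.
We also prove that $\Sigma$ is isolated, up to rotations, among properly
immersed self-shrinkers.

Unlike the round cylinder, $\Sigma$ has nonintegrable Jacobi fields that
are unobstructed at second order. We show that a quadratic and a cubic
obstruction, which act at different scales, cannot cancel each other.
This gives a \L ojasiewicz inequality with the optimal exponent $4/3$,
from which both results follow.
\end{abstract}

\maketitle

\section{Introduction}

A self-shrinker is an immersed submanifold $M^n\subset\R^N$ on which
\[
\Phi:=\mathbf H+x^\perp
\]
vanishes. Equivalently, $\sqrt{-2t}\,M$ is a mean curvature flow, or $M$
is critical for the Gaussian area
\[
F(M)=\int_Me^{-|x|^2/2}.
\]
If $M(t)$, $t<0$, is a mean curvature flow, then the rescaled flow
$M_\tau=e^\tau M(-\frac12e^{-2\tau})$ has normal velocity $\Phi$, and
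Huisken's formula \cite{Huisken} reads
\begin{equation}\label{eq:huisken}
\frac{\mathrm d}{\mathrm d\tau}F(M_\tau)=-\|\Phi\|_{M_\tau}^2,
\qquad
\|\Phi\|_M^2=\int_M|\Phi|^2e^{-|x|^2/2}.
\end{equation}
The subsequential limits of $M_\tau$ are weak self-shrinkers, and they
generate the \emph{tangent flows} at the space-time origin. The
uniqueness problem asks whether the limit is independent of the
subsequence. The related \emph{rigidity} problem asks whether a given
shrinker is isolated modulo rotations.

For smooth limits of multiplicity one, uniqueness was proved by Schulze
\cite{Schulze} in the compact case, with the method of Simon
\cite{Simon}. Chodosh--Schulze \cite{CS} and Lee--Zhao \cite{LZ} treated
the asymptotically conical case. For round cylinders $S^p\times\R^m$,
rigidity is due to Colding--Ilmanen--Minicozzi \cite{CIM} and uniqueness
to Colding--Minicozzi \cite{CM15}, who later allowed any codimension
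\cite{CM23}. Zhu \cite{Zhu} gave a perturbative proof that also applies
to cylinders over Abresch--Langer curves. On these cylinders, every
Jacobi field that does not come from a rotation is obstructed at second
order.

In higher codimension the simplest cross-section after a sphere is a
product of two spheres, and it does not have this property.
Evans--Lotay--Schulze \cite{ELS} proved rigidity of the Clifford torus in
$\R^4$ through an obstruction of third order. Sun and Zhu \cite{SZ}
extended this to all compact products $S^p\times S^q$, with explicit
\L ojasiewicz inequalities. These results leave open both problems for
the \emph{Clifford cylinders}
\[
\Sigma=S^p(\sqrt p)\times S^q(\sqrt q)\times\R^m\times\{0\}
\subset\R^{p+1}\times\R^{q+1}\times\R^m\times\R^{N-n-2}.
\]
Here and below $p,q,m\geq1$, $n=p+q+m$ and $N\geq n+2$.

We first settle the uniqueness problem.

\begin{theorem}\label{thm:unique}
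Let $M(t)$, $t_0\leq t<0$, be a smooth mean curvature flow of closed
immersed $n$-manifolds in $\R^N$. Suppose that one tangent flow at the
space-time origin is $\sqrt{-2t}\,\Sigma$ with multiplicity one. Then it
is the only tangent flow there, and $M_\tau\to\Sigma$ smoothly on compact
sets. Moreover, for large $\tau$,
\[
0\leq F(M_\tau)-F(\Sigma)\leq C\tau^{-2},
\qquad
\int_\tau^\infty\|\Phi\|_{M_\sigma}\,\mathrm d\sigma\leq C\tau^{-1/2}.
\]
\end{theorem}

No Type~I bound is assumed. The theorem applies in particular to
singularities of Lagrangian mean curvature flow modeled on
$S^1\times S^1\times\R^m\subset\mathbb C^{m+2}$.

To state the rigidity theorem, write $Y=S^p(\sqrt p)\times S^q(\sqrt q)$
and denote points of $\Sigma$ by $(y_1,y_2,z)$. The \emph{graph}
$\Sigma_U$ of a map $U=(u_1,u_2,h)$ with values in
$\R^2\times\R^{N-n-2}$ is parametrized by
\begin{equation}\label{eq:graph}
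(y_1,y_2,z)\longmapsto(e^{u_1}y_1,\;e^{u_2}y_2,\;z,\;h).
\end{equation}
We call $M$ a \emph{graph at scale $R$} if, for some $U$ defined on
$Y\times B_R$, the map \eqref{eq:graph} parametrizes bijectively an open
subset of $M$ that contains every point of $M$ with $|x|<R$.

\begin{theorem}\label{thm:rigid}
There is $R=R(p,q,m,N)$ with the following property. If a properly
immersed self-shrinker $M^n\subset\R^N$ is a graph at scale $R$ with
$\|U\|_{C^2}\leq R^{-2}$, then $M$ is a rotation of $\Sigma$.
\end{theorem}

Both theorems are deduced from an inequality for entire graphs. Its norms
and inner product are Gaussian, and are specified in Section~2.

\begin{theorem}\label{thm:loj}
Let $\ell=11n+2$. There are $\eta,C>0$ such that every smooth $U$ on
$\Sigma$ that is orthogonal to the infinitesimal rotations and has
$\|U\|_{C^\ell}\leq\eta$ satisfies
\[
\|U\|_{H^2}^3\leq C\|\Phi\|_{\Sigma_U},
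\qquad
|F(\Sigma_U)-F(\Sigma)|\leq C\|\Phi\|_{\Sigma_U}^{4/3}.
\]
\end{theorem}

The difficulty comes from two kinds of Jacobi fields. A field $X$ that is
independent of $z$ meets an obstruction of size $|X|^3$, whereas a field
$J$ that depends on $z$ meets one of size $|J|^2$. They enter the same
equation, and could cancel when $|J|^2\approx|X|^3$. We exclude this by
testing the equation against $J$. This shows that the quadratic
obstruction is orthogonal to $X$. The cubic obstruction is never
orthogonal to $X$, because it is the gradient of a negative definite
quartic form.

Expanding the equation along Jacobi fields follows \cite{ELS,SZ,Zhu}, and
the quartic form encodes the third order obstruction of \cite{ELS,SZ}. We
compute it directly because we need its sign. The passage from graphs to
flows alternates between extending the graphical region and improving the
estimates on it, as in \cite{CIM,CM15}. For related uses of pseudolocality
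near cylinders, see Sun--Xue \cite{SX} and Bamler--Lai \cite{BL}.

Section~2 expands the Gaussian area and lists the Jacobi fields. The two
obstructions are computed in Section~3 and combined in Section~4 to prove
Theorem~\ref{thm:loj}. Theorems~\ref{thm:unique} and~\ref{thm:rigid} are
proved in Section~5.

\section{Preliminaries}

Set $k_1=p$, $k_2=q$ and $k=p+q$. Let $\gamma$ be the Gaussian area
measure of $\Sigma$, normalized to have mass one. Unmarked integrals and
the norms $\|\cdot\|=\|\cdot\|_{L^2}$ and $\|\cdot\|_{H^j}$ refer to
$\gamma$. We use the inner product
\[
\langle U,U'\rangle=\int\bigl(p\,u_1u_1'+q\,u_2u_2'+h\cdot h'\bigr)
\]
and the pointwise notation $|U|_j=\sum_{i\leq j}|\nabla^iU|$. Gradients
along the three factors are denoted by $\nabla_1,\nabla_2,\partial_z$,
and $\cL=\Delta-z\cdot\partial_z$. Constants depend only on $p,q,m,N$
unless we indicate otherwise.

By \eqref{eq:graph}, $F(\Sigma_U)=F(\Sigma)\cF(U)$, where
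\begin{equation}\label{eq:functional}
\cF(U)=\int
\exp\Bigl(\sum_{j=1}^2k_j\Bigl(u_j-\frac{e^{2u_j}-1}2\Bigr)
-\frac{|h|^2}2\Bigr)\sqrt{\det(I+G)}.
\end{equation}
Here $G$ is the Gram matrix of the one-forms
$\sqrt{k_j}\,e^{u_j}\mathrm du_j$ and the components of $\mathrm dh$,
taken in the metric $e^{2u_1}g_1+e^{2u_2}g_2+\mathrm dz^2$, and $g_1,g_2$
are the metrics of the two spheres. The integrand does not involve $z$
explicitly. It is even in $\partial_zU$, and it is even in $h$.

Let $\cG$ be the gradient of $\cF$. If $U$ is small in $C^1$, then
$|\cG(U)|$ and $|\Phi|$ are pointwise comparable, and so are $\|\cG(U)\|$
and $\|\Phi\|_{\Sigma_U}$. We have $\cG(0)=0$, and the linearization at
$0$ is
\[
\cA(u_1,u_2,h)=-\bigl((\cL+2)u_1,\;(\cL+2)u_2,\;(\cL+1)h\bigr).
\]
The Euler--Lagrange expression has the form
\[
\cG(U)=E(U,\nabla U,\nabla^2U)+z\cdot P(U,\nabla U),
\]
where $E$ and $P$ are smooth and do not involve $z$, and $P=0$ when
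$\partial_zU=0$. Thus $\cG$ preserves independence of $z$. If $U$ and $V$
are small in $C^2$, then
\begin{equation}\label{eq:nonlinear}
\begin{aligned}
|\cG(U+V)-\cG(U)-\cA V|
&\leq C(|U|_2+|V|_2)|V|_2\\
&\quad+C|z|(|U|_1+|V|_1)|V|_1.
\end{aligned}
\end{equation}
We also use the standard estimates
\begin{align}
\bigl\||z|V\bigr\|&\leq C\|V\|_{H^1},
\label{eq:hardy}\\
\|V\|_{H^2}&\leq C\|\cA V\|\qquad\text{for }V\perp\ker\cA.
\label{eq:elliptic}
\end{align}
The first follows by integration by parts. The second follows from the
weighted Bochner formula and the discreteness of the spectrum of $\cL$.

The spectrum of $-\Delta$ on $S^p(\sqrt p)$ begins with $0,1,2+\frac2p$,
and the Hermite polynomials of degree $j$ on $\R^m$ have eigenvalue $j$
for $-\cL$. Hence $\ker(\cL+1)$ consists of the linear functions. The
part of $\ker\cA$ with $h=0$ is $\cK_0\oplus\cK_1\oplus\cK_2$, where the
components $u_1,u_2$ of an element are
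\begin{itemize}
\item for $\cK_0$, bilinear functions $\psi(y_1,y_2)$;
\item for $\cK_1$, bilinear functions of $z$ and $y=(y_1,y_2)$;
\item for $\cK_2$, Hermite polynomials of degree two in $z$.
\end{itemize}
The space $\cR$ of infinitesimal rotations is spanned by the maps
$(0,0,h)$ with $h$ linear, together with the pairs
\[
(\psi/p,-\psi/q),\qquad (z_\alpha l(y_1),0),\qquad (0,z_\alpha l(y_2)),
\]
where $\psi$ is bilinear and $l$ is linear. Therefore the elements of
$\cK_0\cap\cR^\perp$ are the pairs $(\psi,\psi)$, and the elements of
$(\cK_1\oplus\cK_2)\cap\cR^\perp$ are
\begin{equation}\label{eq:J}
J=(B_1+b,\;B_2+a),\qquad
a=\sum_\alpha z_\alpha a_\alpha(y_1),\quad
b=\sum_\alpha z_\alpha b_\alpha(y_2),
\end{equation}
with $a_\alpha,b_\alpha$ linear and $(B_1,B_2)\in\cK_2$.

For $h=0$ and $u=(u_1,u_2)$, write the Taylor expansion of
\eqref{eq:functional} as $\cF=1+F_2+F_3+F_4+\cdots$. Since
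$u-\frac12(e^{2u}-1)=-u^2-\frac23u^3-\frac13u^4-\cdots$, we obtain
$F_2(u)=\frac12\langle\cA u,u\rangle$ and
\begin{equation}\label{eq:F3}
\begin{aligned}
F_3(u)={}&\sum_jk_j\int\Bigl(u_j|\partial_zu_j|^2-\frac23u_j^3\Bigr)\\
&+\int(u_1-u_2)\bigl(p|\nabla_2u_1|^2-q|\nabla_1u_2|^2\bigr).
\end{aligned}
\end{equation}
If $u_1=u_2=\psi$ is independent of $z$, then
$\det(I+G)=1+k|\nabla\psi|^2$, and so
\begin{equation}\label{eq:F4}
F_4(\psi,\psi)=\int\Bigl(\Bigl(\frac{k^2}2-\frac k3\Bigr)\psi^4
-\frac{k^2}2\psi^2|\nabla\psi|^2-\frac{k^2}8|\nabla\psi|^4\Bigr).
\end{equation}

\section{The two obstructions}

We begin with the Jacobi fields that vary along the axis.

\begin{proposition}\label{prop:cubic}
Let $J$ be as in \eqref{eq:J}. If $\mathrm dF_3(J)w=0$ for every
$w\in\cK_0\oplus\cK_2$, then $J=0$.
\end{proposition}

\begin{proof}
Let $W(z)$ be a Hermite polynomial of degree two. Then
$\int\partial_z(J_1^2)\cdot\partial_zW=2\int J_1^2W$, so \eqref{eq:F3}
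gives
\[
\mathrm dF_3(J)(W,0)
=\int W\bigl(p|\partial_zJ_1|^2+p|\nabla_2b|^2-q|\nabla_1a|^2\bigr).
\]
Denote the average over $Y$ by $[\,\cdot\,]$. The average of the
expression in parentheses is a constant plus the quadratic form
$p|\partial_zB_1|^2+p[b^2]-q[a^2]$ in $z$. A quadratic form orthogonal to
every $W$ is zero. Together with the same argument for $(0,W)$, this
gives
\[
p|\partial_zB_1|^2+p[b^2]-q[a^2]=0,
\qquad
q|\partial_zB_2|^2+q[a^2]-p[b^2]=0.
\]
Adding these identities shows that $B_1=B_2=0$. Consequently,
\begin{equation}\label{eq:gram}
p[b_\alpha b_\beta]=q[a_\alpha a_\beta]
\qquad\text{for all }\alpha,\beta.
\end{equation}

Now $J=(b,a)$. A bilinear function $\psi$ has mean zero in each of $y_1$
and $y_2$, so
\begin{align*}
\mathrm dF_3(J)(\psi,\psi)
&=2\int(b-a)\bigl(p\nabla_2b\cdot\nabla_2\psi
-q\nabla_1a\cdot\nabla_1\psi\bigr)\\
&=-2k\int ab\,\psi.
\end{align*}
Choose $\psi=\sum_\alpha a_\alpha b_\alpha$. By \eqref{eq:gram},
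\[
0=\sum_{\alpha,\beta}[a_\alpha a_\beta][b_\alpha b_\beta]
=\frac qp\sum_{\alpha,\beta}[a_\alpha a_\beta]^2.
\]
Hence $a=0$, and then $b=0$.
\end{proof}

The symmetry $y_1\mapsto-y_1$ preserves $\cF$ and acts as $-1$ on
$\cK_0$. Thus $F_3$ vanishes on $\cK_0$. For $X\in\cK_0$, the gradient
$\operatorname{grad}F_3(X)$ is therefore orthogonal to $\cK_0$. It is
also independent of $z$, and hence orthogonal to $\ker\cA$. Define
\begin{equation}\label{eq:Q}
Q(X)=F_4(X)-\frac12\bigl\langle\operatorname{grad}F_3(X),\,
\cA^{-1}\operatorname{grad}F_3(X)\bigr\rangle.
\end{equation}

\begin{proposition}\label{prop:quartic}
If $\psi\neq0$ is bilinear, then $Q(\psi,\psi)<0$.
\end{proposition}

\begin{proof}
We may assume $p\leq q$. Write a variation as
$w=w'(1,1)+\frac{w''}k(q,-p)$. Then
$\langle w,w\rangle=\int(kw'^2+\frac{pq}kw''^2)$, and \eqref{eq:F3} gives
\[
\mathrm dF_3(\psi,\psi)w=\int(-2k\psi^2w'+\omega w''),
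\qquad
\omega=p|\nabla_2\psi|^2-q|\nabla_1\psi|^2.
\]
Letting $\cA=-\Delta-2$ act on scalar functions on $Y$, we get
\begin{equation}\label{eq:Q-scalar}
Q(\psi,\psi)=F_4(\psi,\psi)-2k\int\psi^2\cA^{-1}\psi^2
-\frac k{2pq}\int\omega\,\cA^{-1}\omega.
\end{equation}

Decompose $\psi^2$ into spherical harmonics of bidegrees
$\iota\in\{00,20,02,22\}$, and let $N_\iota$ be the squared norms of the
four components. Since $|\nabla_j\psi|^2=\frac12\Delta_j\psi^2+\psi^2$,
each component of $|\nabla_j\psi|^2$ is a multiple of the corresponding
component of $\psi^2$. The multiple is $1$ if the degree in $y_j$ is $0$,
and $-1/k_j$ if it is $2$. Let $\lambda_\iota$ and $\beta_\iota$ be the
resulting multiples for $|\nabla\psi|^2$ and $\omega$. With
$\kappa=\frac1p+\frac1q\leq2$, we have
\[
\lambda_{00}=2,\quad
\lambda_{20}=1-\tfrac1p,\quad
\lambda_{02}=1-\tfrac1q,\quad
\lambda_{22}=-\kappa,\qquad
\beta_{00}=p-q.
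\]
The operator $\cA$ acts on the component $\iota$ by $2(1-\lambda_\iota)$.
Multiplying $\Delta\psi=-2\psi$ by $\psi^3$ and integrating gives
\begin{equation}\label{eq:relation}
\sum_\iota\Bigl(\lambda_\iota-\frac23\Bigr)N_\iota=0.
\end{equation}

Put $d=(p-q)^2/(pq)$. Substitute \eqref{eq:F4} into \eqref{eq:Q-scalar}
and add a multiple of \eqref{eq:relation}. The result is
$Q(\psi,\psi)=k\sum_\iota c_\iota N_\iota$, where
\[
c_\iota=\frac{k-2}4\lambda_\iota-\frac k8\lambda_\iota^2
-\frac{1+\beta_\iota^2/(4pq)}{1-\lambda_\iota}
+\frac{3d}{16}\Bigl(\frac23-\lambda_\iota\Bigr).
\]
Direct substitution gives $c_{00}=0$. Since $|p-q|\leq k-2$, we have
$d\leq(k-2)\kappa$, and hence
\[
c_{22}\leq-\frac d4-\frac{d\kappa}8-\frac1{1+\kappa}
+\frac d8+\frac{3d\kappa}{16}
\leq-\frac1{1+\kappa}.
\]
For the two remaining indices $0\leq\lambda_\iota<1$. The first two terms
of $c_\iota$ then add up to at most $k/8$, and the last term is at most
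$d/8\leq k/8$. Thus
\[
c_{20}\leq\frac k4-p,\qquad c_{02}\leq\frac k4-q\leq-\frac k4.
\]

Write $\psi=\theta_1^TD\theta_2$, where $\theta_j=y_j/|y_j|$, and set
$S=D^TD$. The formula for the variance of a quadratic form on a sphere
gives
\[
N_{20}=\frac{2\bigl(\operatorname{tr}S^2
-\frac{(\operatorname{tr}S)^2}{p+1}\bigr)}{(p+1)(p+3)(q+1)^2},
\qquad
N_{02}=\frac{2\bigl(\operatorname{tr}S^2
-\frac{(\operatorname{tr}S)^2}{q+1}\bigr)}{(q+1)(q+3)(p+1)^2}.
\]
As $p\leq q$, it follows that $N_{20}\leq N_{02}$. Since
$c_{20}+c_{02}\leq-k/2$, we obtain, for either sign of $c_{20}$,
\[
\frac1kQ(\psi,\psi)\leq-\frac k4N_{02}-\frac{N_{22}}{1+\kappa}.
\]
If the right side were zero, then $N_{20}=N_{02}=N_{22}=0$, and
\eqref{eq:relation} would give $\psi=0$.
\end{proof}

\section{A \L ojasiewicz inequality for entire graphs}

We first estimate a graph with $h=0$ in terms of a single scale $\delta$.
The obstructions then bound $\delta^3$ by the gradient.

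Let $u=(u_1,u_2)$ be orthogonal to $\cR$, with $\|u\|_{C^\ell}\leq\eta$.
Let $\bar u$ be its Gaussian average in $z$, and put $v=u-\bar u$. Let
$X$ be the projection of $\bar u$ to $\cK_0$, and let $J$ be the
projection of $v$ to $\cK_1\oplus\cK_2$. Both $X$ and $J$ are orthogonal
to $\cR$. Set
\[
\zeta=\|\cG(u)\|,\qquad
\varepsilon=\|v\|_{H^2},\qquad
\delta=\|X\|+\varepsilon^{2/3}+\zeta^{1/3}.
\]
Note that $\delta\leq C\eta^{1/3}$.

If $w$ has zero average in $z$, then $\mathrm d\cF(\bar u)w=0$. If $w$ is
independent of $z$, then $\mathrm d^2\cF(\bar u)(v,w)=0$. Both facts hold
because the integrand in \eqref{eq:functional} does not involve $z$ and
is even in $\partial_zU$.

\begin{lemma}\label{lem:reduction}
If $\eta$ is small, then
\begin{align}
\|\bar u-X\|_{C^2}&\leq C\delta^2,
\label{eq:ubar}\\
|\mathrm d\cF(\bar u)w-\mathrm dQ(X)w|&\leq C\delta^{7/2}\|w\|
\qquad(w\in\cK_0),
\label{eq:reduced}\\
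\|v-J\|_{H^2}&\leq C\delta^{5/2},
\label{eq:v}\\
|\cF(u)-1|&\leq C\delta^4.
\label{eq:energy}
\end{align}
\end{lemma}

\begin{proof}
Let $w$ be independent of $z$. Expanding $\mathrm d\cF(u)w$ about
$\bar u$ gives
\[
|\langle\cG(\bar u),w\rangle|
\leq C(\zeta+\varepsilon^2)\|w\|_{C^1}
\leq C\delta^3\|w\|_{H^n(Y)}.
\]
Thus $\cG(\bar u)$ is $O(\delta^3)$ in $H^{-n}(Y)$. It is bounded in
$H^{11n}(Y)$ by the choice of $\ell$, and interpolation yields
\[
\|\cG(\bar u)\|_{H^n(Y)}\leq C\delta^{5/2}.
\]
The map $\cG:H^{n+2}(Y)\to H^n(Y)$ is smooth near $0$. Hence
$\xi=\bar u-X$ satisfies
$\|\xi\|_{H^{n+2}}\leq C(\delta^{5/2}+\|\bar u\|_{H^{n+2}}^2)$. For small
$\eta$ the part of the right side that is quadratic in $\xi$ can be
absorbed. This gives $\|\xi\|_{H^{n+2}}\leq C\delta^2$, and hence
\eqref{eq:ubar}. Using the equation once more,
\[
\xi=-\cA^{-1}\operatorname{grad}F_3(X)+O(\delta^{5/2})
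\qquad\text{in }H^{n+2}(Y).
\]
For $w\in\cK_0$ we have $\cA w=0$ and $\mathrm dF_3(X)w=0$, so
\[
\mathrm d\cF(\bar u)w
=\mathrm d^2F_3(X)(\xi,w)+\mathrm dF_4(X)w+O(\delta^4)\|w\|.
\]
The last two formulas and \eqref{eq:Q} prove \eqref{eq:reduced}.

Next apply \eqref{eq:nonlinear} to $\bar u$ and $v$, and subtract
averages in $z$. This removes $\cG(\bar u)$ and leaves $\cA v$ unchanged.
By \eqref{eq:hardy}, \eqref{eq:elliptic} and \eqref{eq:ubar},
\[
\|v-J\|_{H^2}\leq
C\Bigl(\zeta+\delta\varepsilon
+\bigl\||v|_2^2+|z|\,|v|_1^2\bigr\|\Bigr).
\]
Pointwise, for $j=1,2$,
\[
|v|_j^2\leq|J|_j^2+2|v|_j|v-J|_j\leq|J|_j^2+C\eta|v-J|_j.
\]
Also $J$ lies in a finite-dimensional space of polynomials, and
$\|J\|\leq C\varepsilon$. The last norm above is therefore at most
$C\varepsilon^2+C\eta\|v-J\|_{H^2}$. Absorbing the second term proves
\eqref{eq:v}, because $\varepsilon\leq\delta^{3/2}$ and
$\zeta\leq\delta^3$.

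Finally, $\cA X=0$ and $F_3(X)=0$ give $\cF(\bar u)=1+O(\delta^4)$. Since
$\mathrm d\cF(\bar u)v=0$ and $\cA J=0$,
\[
|\cF(u)-\cF(\bar u)|\leq
C\Bigl(\|v-J\|_{H^1}^2+\delta\varepsilon^2+\int|v|_1^3\Bigr).
\]
Moreover,
\[
\int|v|_1^3\leq2\int|v|_1\bigl(|J|_1^2+|v-J|_1^2\bigr)
\leq C(\varepsilon^3+\delta^5).
\]
This proves \eqref{eq:energy}.
\end{proof}

\begin{proposition}\label{prop:delta}
If $\eta$ is small, then $\delta^3\leq C\zeta$.
\end{proposition}

\begin{proof}
Otherwise there is a sequence of maps $u$, whose index we suppress, with
$\|u\|_{C^\ell}\to0$, $\delta>0$ and $\zeta/\delta^3\to0$. By
\eqref{eq:v}, we may pass to a subsequence such that
\[
\delta^{-1}X\to X_\infty=(\psi,\psi),
\qquad
\delta^{-3/2}v\to J_\infty\quad\text{in }H^2.
\]
Here $J_\infty$ has the form \eqref{eq:J}, and
\begin{equation}\label{eq:normalized}
\|X_\infty\|+\|J_\infty\|_{H^2}^{2/3}=1.
\end{equation}

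Let $w$ be a test map with $|w|_1\leq C(1+|z|^2)$. Then
$\mathrm d\cF(u)w=O(\zeta)=o(\delta^3)$. In the Taylor expansion of
$\mathrm d\cF(u)w$ about $\bar u$, the second order remainder is
\[
\frac12\mathrm d^3\cF(0)(v,v,w)+o(1)\int|v|_1^2|w|_1.
\]
By \eqref{eq:hardy}, the $H^2$ norm of $v$ controls
$\|(1+|z|)|v|_1\|$. It follows that
\begin{equation}\label{eq:master}
\mathrm d\cF(\bar u)w+\mathrm d^2\cF(\bar u)(v,w)
+\delta^3\,\mathrm dF_3(J_\infty)w=o(\delta^3),
\end{equation}
uniformly over such $w$. We make three choices of $w$.

First let $w\in\cK_0$. The second term in \eqref{eq:master} vanishes, and
\eqref{eq:reduced} gives
\begin{equation}\label{eq:K0}
\mathrm dQ(X_\infty)w+\mathrm dF_3(J_\infty)w=0
\qquad(w\in\cK_0).
\end{equation}

Next let $w=J_\infty$. Now the first term vanishes. Since
$\cA J_\infty=0$, the second term is
\[
\delta^{5/2}\bigl(\mathrm d^3\cF(0)(X_\infty,J_\infty,J_\infty)+o(1)\bigr),
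\]
while the others are $O(\delta^3)$. Hence
$\mathrm dF_3(J_\infty)X_\infty=0$. Taking $w=X_\infty$ in \eqref{eq:K0}
now gives $4Q(X_\infty)=0$. By Proposition~\ref{prop:quartic},
$X_\infty=0$. Then \eqref{eq:K0} says that $\mathrm dF_3(J_\infty)$
vanishes on $\cK_0$.

Finally let $w_0=(W,0)$ or $(0,W)$, where $W$ is a Hermite polynomial of
degree two. Define $g$ by
\[
\langle g,V\rangle=\mathrm d^3\cF(0)(X,w_0,V)
\qquad\text{for all }V.
\]
Integration by parts in \eqref{eq:F3} shows that each component of $g$ is
$W$ times a bilinear function on $Y$ of size $O(\delta)$. In particular,
$\cA g=2g$ and $g$ has zero average in $z$. Take $w=w_0-\frac12g$. Then
$\mathrm d\cF(\bar u)w=0$, and \eqref{eq:ubar} gives
\[
\mathrm d^2\cF(\bar u)(v,w)
=\langle\cA w,v\rangle+\langle g,v\rangle+O(\delta^2\varepsilon)
=O(\delta^{7/2}).
\]
Thus \eqref{eq:master} yields $\mathrm dF_3(J_\infty)w_0=0$.

We have shown that $\mathrm dF_3(J_\infty)$ vanishes on
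$\cK_0\oplus\cK_2$. Proposition~\ref{prop:cubic} gives $J_\infty=0$,
which contradicts \eqref{eq:normalized}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:loj}]
Let $U=(u,h)$. By evenness, $\cG(u,0)$ has no $h$-component. From
\eqref{eq:nonlinear} and \eqref{eq:hardy},
\[
\|\cG(u,h)-\cG(u,0)-\cA(0,h)\|\leq C\eta\|h\|_{H^2}.
\]
Since $U\perp\cR$, the components of $h$ are orthogonal to $\ker(\cL+1)$.
For small $\eta$, \eqref{eq:elliptic} therefore gives
\[
\|h\|_{H^2}+\|\cG(u,0)\|\leq C\|\cG(U)\|.
\]
Evenness also gives $|\cF(u,h)-\cF(u,0)|\leq C\|h\|_{H^1}^2$. By
Lemma~\ref{lem:reduction}, $\|u\|_{H^2}\leq C\delta$ and
$|\cF(u,0)-1|\leq C\delta^4$. Proposition~\ref{prop:delta} gives
$\delta^3\leq C\|\cG(U)\|$, and both inequalities follow.
\end{proof}

\begin{remark}\label{rem:sharp}
Neither exponent can be improved. For $X=t(\psi,\psi)$ with $\psi\neq0$,
the map $u=X-\cA^{-1}\operatorname{grad}F_3(X)$ has size comparable to
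$t$ and satisfies $\cG(u)=O(t^3)$. On the other hand,
$\cF(u)-1=t^4Q(\psi,\psi)+O(t^5)$.
\end{remark}

\section{Uniqueness and rigidity}

We now apply Theorem~\ref{thm:loj} to submanifolds that are graphs only
on a large ball. The rescaled flow enlarges that ball by a large fixed
factor, which makes the cutoff errors negligible. All flows in this
section are smooth and properly immersed.

We use the pseudolocality theorem of Chen and Yin
\cite[Theorem~7.5]{CY}. It provides $\epsilon_0=\epsilon_0(n,N)>0$ with
the following property. Let $M(t)$ be a mean curvature flow without
boundary in $B_r(x_0)$, where $r\leq1$ and $x_0\in M(0)$. If
$M(0)\cap B_r(x_0)$ is a single graph over its tangent plane at $x_0$ and
has $|A|\leq r^{-1}$, then
\begin{equation}\label{eq:pseudo}
|A|\leq(\epsilon_0r)^{-1}
\quad\text{on }M(t)\cap B_{\epsilon_0r}(x_0),
\qquad0\leq t\leq(\epsilon_0r)^2.
\end{equation}

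\begin{lemma}\label{lem:extension}
Fix $T\geq2$. Let $M_\tau$ be a rescaled flow such that $M_0$ is a graph
at scale $R$ with $\|U\|_{C^2}\leq R^{-2}$. If $R\geq R_0(T)$ and
$1\leq\tau\leq T+1$, then $M_\tau$ is a graph at scale $e^{\tau/2}R$, and
its graph function satisfies
\[
\|U\|_{C^0}\leq C(T)R^{-2},
\qquad
\|U\|_{C^j}\leq C(T,j)\quad\text{for all }j.
\]
\end{lemma}

\begin{proof}
We first take one short step. Assume only that $\|U\|_{C^2}\leq\eta_0$
and $\|U\|_{C^0}\leq KR^{-2}$ at time $0$, where $\eta_0$ is a small
fixed number. We prove the conclusion for $\tau\in[\tau_*/2,\tau_*]$,
where $\tau_*\in(0,1)$ is small and independent of $K$. The other
constants may depend on $K$.

Consider the mean curvature flow $M(t)=e^{-\tau}M_\tau$, where
$t=\frac12(1-e^{-2\tau})$ and $0\leq\tau\leq\tau_*$. Write points of
$\R^N$ as $(x_1,x_2,z,h)$ and set
\[
r_j=\sqrt{k_j(1-2t)},
\qquad
w=(|x_1|-r_1,\;|x_2|-r_2,\;h).
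\]
Then $|w|$ is the distance to $\Sigma(t)=\sqrt{1-2t}\,\Sigma$. Comparison
with shrinking spheres shows that $M(t)$ lies within distance
$\sqrt{2nt}$ of $M(0)$. Hence, if $\eta_0$ and $\tau_*$ are small, $|w|$
is small on $M(t)\cap B_{R-2}$, and \eqref{eq:pseudo} gives $|A|\leq C$
there.

The ambient gradients of the $N-n$ components of $w$ are orthonormal.
For an orthonormal basis of their orthogonal complement, the squared
lengths of the parts normal to $M(t)$ therefore add up to
$|\nabla w|^2$. It follows that
\[
(\partial_t-\Delta)w_j=\frac{k_j}{r_j}-\frac{k_j-d_j}{|x_j|},
\qquad0\leq d_j\leq|\nabla w|^2,\qquad j=1,2.
\]
Also $(\partial_t-\Delta)h=0$. Thus, on $M(t)\cap B_{R-2}$,
\[
(\partial_t-\Delta)|w|^2
\leq C_1|w|^2-(2-C|w|)|\nabla w|^2\leq C_1|w|^2.
\]
Define $c>0$ by $1-3c=e^{-\tau_*/4}$, and let $x_0\in B_{(1-2c)R}$. The
function
\[
e^{-C_1t}|w|^2-(cR)^{-4}\bigl(|x-x_0|^2+(2n+4)t\bigr)^2
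\]
is a subsolution of the heat equation on $M(t)\cap B_{cR}(x_0)$, and it is
nonpositive on the lateral boundary. The maximum principle gives
$|w|\leq CR^{-2}$ on $M(t)\cap B_{(1-2c)R}$.

Together with the curvature bound, this gives $|\nabla w|\leq CR^{-1}$ on
a slightly smaller ball. The nearest point projection to $\Sigma(t)$ is
therefore a covering over $\{|z|<(1-3c)R\}$. Its number of sheets is
constant in $t$, and so equals one. The interior estimates of \cite{EH},
whose proof applies in any codimension, bound all derivatives of $A$ for
$\tau\geq\tau_*/2$. Since $(1-3c)e^\tau\geq e^{\tau/2}$ for such $\tau$,
rescaling completes the short step.

By interpolation, the new graph function again has $C^2$ norm at most
$\eta_0$ when $R$ is large. Every $\tau\in[1,T+1]$ is a sum of boundedly
many numbers in $[\tau_*/2,\tau_*]$, so iteration proves the lemma.
\end{proof}

For $s=e^{-R^2}$, we say that $M$ is \emph{$s$-cylindrical} if some
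rotation of $M$ is a graph at scale $R$ with $\|U\|_{C^2}\leq R^{-2}$.
From now on $T=6$, so that $e^{(T-1)/2}>10$.

\begin{proposition}\label{prop:step}
For each $\Lambda$ there are $s_0\in(0,\frac12]$ and $C$ with the
following property. Let $M_\tau$ be a rescaled flow with
\begin{equation}\label{eq:Lambda}
\int_{M_\tau}e^{-|x|^2/4}\leq\Lambda.
\end{equation}
Suppose that $M_0$ is $s$-cylindrical with $s\leq s_0$, that
$T-1\leq\tau\leq T+1$, and that $\zeta=\|\Phi\|_{M_\tau}\leq s_0^3$. Put
$s'=\zeta^{1/3}+s^2$. Then $M_\tau$ is $s'$-cylindrical, and
\[
|F(M_\tau)-F(\Sigma)|\leq C(s')^4.
\]
\end{proposition}

\begin{proof}
Write $s=e^{-R^2}$, and rotate so that $M_0$ is a graph over $\Sigma$. By
Lemma~\ref{lem:extension} and interpolation, $M_\tau$ is a graph at scale
$10R$ with $\|U\|_{C^0}\leq CR^{-2}$ and
$\|U\|_{C^{\ell+1}}\leq CR^{-1}$. Let $\chi(z)$ be a cutoff with
uniformly bounded derivatives, equal to $1$ on $B_{8R}$ and supported in
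$B_{8R+1}$.

We first arrange orthogonality to $\cR$. Let
$\mathfrak m\subset\mathfrak{so}(N)$ be a complement to the Lie algebra
of the stabilizer of $\Sigma$. For $B\in\mathfrak m$ with
$|B|\leq R^{-3/2}$, the submanifold $e^BM_\tau$ is a graph at scale $9R$
of a map $U^B$ with $\|U^B\|_{C^\ell}\leq CR^{-1/2}$. Let $\Psi(B)$ be
the projection of $\chi U^B$ to $\cR$. Then $|\Psi(0)|\leq CR^{-2}$. The
derivative of $U^B$ in a unit direction of $\mathfrak m$ differs from the
corresponding infinitesimal rotation by at most $CR^{-1/2}(1+|z|)$.
Hence, as $R\to\infty$, $\mathrm d\Psi$ tends uniformly to the natural
isomorphism $\mathfrak m\to\cR$. By the inverse function theorem, $\Psi$
has a zero with $|B|\leq CR^{-2}$. Apply this rotation and set
$V=\chi U^B$.

Theorem~\ref{thm:loj} applies to $V$. The graph $\Sigma_V$ agrees with
$M_\tau$ over $Y\times B_{8R}$, and the remaining parts of both lie in
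$\{|x|\geq8R\}$. On $\Sigma_V$ we have $|\Phi|\leq C(1+|z|)$. Together
with \eqref{eq:Lambda}, this gives
\[
\|\Phi\|_{\Sigma_V}\leq\zeta+Cs^6\leq C(s')^3,
\qquad
|F(M_\tau)-F(\Sigma_V)|\leq Cs^{16}.
\]
The theorem now yields the asserted bound for $F$, and also
$\|V\|\leq Cs'$.

Write $s'=e^{-R'^2}$, so that $R'\leq\sqrt2R$. The unweighted $L^2$ norm
of $V$ on $Y\times B_{R'+1}$ is at most
\[
Ce^{-R'^2+(R'+1)^2/4}\leq Ce^{-R'^2/2}.
\]
Interpolating on unit balls with the $C^\ell$ bound, we get
$\|V\|_{C^2(Y\times B_{R'})}\leq Ce^{-cR'^2}$ for some $c>0$. This is at
most $(R')^{-2}$ if $s_0$ is small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
A properly immersed self-shrinker has Euclidean volume growth \cite{DX}.
We may therefore integrate
\[
\operatorname{div}_M\bigl(e^{-|x|^2/4}x^T\bigr)
=\Bigl(n-|x^\perp|^2-\frac12|x^T|^2\Bigr)e^{-|x|^2/4}
\]
to obtain $\int_M(|x|^2-2n)e^{-|x|^2/4}\leq0$. Hence
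\[
\int_Me^{-|x|^2/4}\leq(2n+1)\operatorname{Vol}\bigl(M\cap B_{\sqrt{2n+1}}\bigr).
\]
For large $R$, the graphical hypothesis bounds the right side by a
constant $\Lambda=\Lambda(p,q,m,N)$.

Take $s_0$ from Proposition~\ref{prop:step}, decreasing it if necessary,
and define $R$ by $e^{-R^2}=s_0$. The constant family $M_\tau=M$ is a
rescaled flow with $\zeta=0$. Repeated application of the proposition
shows that $M$ is $s_0^{2^j}$-cylindrical for every $j$. A subsequence of
the associated rotations converges, and the limit maps $M$ onto $\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
The monotonicity formula gives \eqref{eq:Lambda} for some $\Lambda$
depending on the flow, and $F(M_\tau)$ decreases to $F(\Sigma)$. Because
the tangent flow has multiplicity one, the local regularity theorem
\cite{White} shows that $M_\tau\to\Sigma$ smoothly on compact sets along
a sequence of times. After translating $\tau$, we may thus assume that
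$M_0$ is $s_0$-cylindrical and that $F(M_0)-F(\Sigma)\leq(s_0/2)^6$.

Set $\tau_0=0$. For $j\geq1$, use \eqref{eq:huisken} to choose
$\tau_j\in[jT,jT+1]$ such that $\zeta_j=\|\Phi\|_{M_{\tau_j}}$ satisfies
\[
\zeta_j^2\leq F(M_{jT})-F(M_{jT+1}).
\]
Put $E_j=F(M_{\tau_j})-F(\Sigma)$, so that
$\sum_{i>j}\zeta_i^2\leq E_j$. Define $s_{j+1}=\zeta_{j+1}^{1/3}+s_j^2$.
By induction, $s_j\leq s_0$ and $M_{\tau_j}$ is $s_j$-cylindrical. With
$a_j=s_j^3\leq\frac18$, Proposition~\ref{prop:step} gives, for $j\geq1$,
\[
E_j\leq Ca_j^{4/3},
\qquad
a_{j+1}\leq4(\zeta_{j+1}+a_j^2)\leq4\zeta_{j+1}+\frac12a_j.
\]
Squaring the second inequality and summing, we find
$\sum_{i\geq j}a_i^2\leq2a_j^2+64E_j$. Hence the positive numbers
$Z_j=E_j+\sum_{i\geq j}a_i^2$ satisfy
\begin{equation}\label{eq:discrete}
Z_j^{3/2}\leq Ca_j^2\leq C(Z_j-Z_{j+1}).
\end{equation}
It follows that $Z_{j+1}^{-1/2}-Z_j^{-1/2}$ is bounded below by a
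positive constant. Thus $Z_j\leq Cj^{-2}$, which proves the estimate for
$F$. By \eqref{eq:huisken} and \eqref{eq:discrete},
\begin{align*}
\int_{\tau_j}^{\tau_{j+1}}\|\Phi\|_{M_\tau}\,\mathrm d\tau
&\leq C(Z_j-Z_{j+1})^{1/2}\\
&\leq CZ_j^{-3/4}(Z_j-Z_{j+1})
\leq C\bigl(Z_j^{1/4}-Z_{j+1}^{1/4}\bigr).
\end{align*}
Summation gives the second estimate of the theorem.

For $\theta\in C_c^1(\R^N)$,
\[
\frac{\mathrm d}{\mathrm d\tau}\int_{M_\tau}\theta\,e^{-|x|^2/2}
=\int_{M_\tau}\bigl(D\theta\cdot\Phi-\theta|\Phi|^2\bigr)e^{-|x|^2/2},
\]
and the right side is now known to be integrable in $\tau$. The area
measures of $M_\tau$ therefore converge as $\tau\to\infty$, necessarily
to that of $\Sigma$. So the tangent flow is unique, and local regularity
makes the convergence smooth on compact sets.
\end{proof}

\begin{remark}\label{rem:more}
The proof uses that $Y$ has exactly two factors. With three or more
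spheres, no product of antipodal maps acts as $-1$ on all the Jacobi
fields that are independent of $z$. The reduction to a quartic form then
needs a different argument, and we make no claim about that case.
\end{remark}

\end{document}
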